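\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs,enumerate}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\cat}[1]{\mathscr{#1}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\hh}{\mathsf h}
\newcommand{\vv}{\mathsf v}
\newcommand{\lo}{\underline{\varphi}}
\newcommand{\up}{\overline{\varphi}}

\begin{document}

\title{Entropy of Kronecker moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Douglas's conjecture that the exponential growth rate of the Euler characteristics of Kronecker moduli spaces exists and depends continuously on the slope. More generally, we establish this for the wall functions of all wild cluster scattering diagrams of rank two. Different slopes are compared by letting a part of the scattering factorization act on a monomial and counting marked words. We also show that the closed formula for the growth rate proposed by Weist fails on every interval of slopes.
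\end{abstract}

\maketitle

\section{Introduction}

The representations of the quiver with $m\ge 3$ arrows $1\to 2$ form a wild category, yet the stable ones are parametrized by very well-behaved varieties. Call $q/p$ the \emph{slope} of a representation of dimension $(p,q)$, and call the representation \emph{stable} if all its non-zero proper subrepresentations have greater slope. For coprime $p,q$ the stable complex representations form a smooth projective variety $M_{p,q}$, the \emph{Kronecker moduli space}. It has positive dimension precisely when $q/p$ lies between the roots $r_-<r_+$ of $r^2-mr+1$.

A conjecture of M.~Douglas, formulated in~\cite{W1}, predicts that $\frac1p\log\chi(M_{p,q})$ converges to a continuous function of~$r$ as $p\to\infty$ and $q/p\to r$. Each ray contains at most one coprime vector, so the conjecture requires a comparison of moduli spaces of different slopes.

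These Euler characteristics can be described in the language of Berenstein and Greenstein~\cite{BG}, which builds on work of Reineke~\cite{R1}. To a finitary category~$\cat A$ one attaches its exponential $\Exp_{\cat A}=\sum[M]$, the sum of all isomorphism classes in the completed Hall algebra. One then factors it in two ways, integrates, and lets the factors act by conjugation. For representations of our quiver over a finite field the two factorizations are
\begin{equation}\label{eq:Hall}
\Exp_{\cat A_{(1,0)}}\Exp_{\cat A_{(0,1)}}=\Exp_{\cat A}=\prod_n\Exp_{\cat A_n}.
\end{equation}
Here $n=(n_1,n_2)$ runs over the primitive vectors in $\ZZ_{\ge0}^2$, and $\cat A_n$ is the category of semistable representations of slope $n_2/n_1$. In all such products the slope decreases from left to right.

The identity obtained from~\eqref{eq:Hall} by conjugation makes sense for any two positive integers $b,c$, our quiver being the case $b=c=m$. Put $X=x_1^b$, $Y=x_2^c$ and $n\wedge\nu=n_1\nu_2-n_2\nu_1$. For $f\in 1+x^n\QQ[[x^n]]$ define an automorphism of $\QQ[[x_1,x_2]][x_1^{-1},x_2^{-1}]$ by
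$$
\theta_{n,f}(x^\nu)=x^\nu f^{\,n\wedge\nu},\qquad \nu\in\ZZ^2.
$$
Let $\theta_1=\theta_{(1,0),1+X}$ and $\theta_2=\theta_{(0,1),1+Y}$. By~\cite{KS} (see also~\cite{GP}) there is a unique factorization
\begin{equation}\label{eq:fact}
\theta_1\theta_2=\prod_n\theta_n,\qquad \theta_n=\theta_{n,f_n},
\end{equation}
and the \emph{wall functions} $f_n$ are power series in $X,Y$, with $f_{(1,0)}=1+X$ and $f_{(0,1)}=1+Y$.

\begin{definition}
For $\alpha=(p,q)\in\ZZ_{\ge0}^2\setminus\{0\}$, the \emph{wall coefficient} $\tau(\alpha)$ is the coefficient of $X^pY^q$ in~$f_n$, where $n$ is the primitive vector proportional to $(bp,cq)$.
\end{definition}

The following result of Reineke~\cite{R2} ties these numbers to the conjecture. We recall in~\S\ref{sec:Hall} how it follows from~\eqref{eq:Hall}.

\begin{proposition}\label{prop:chi}
If $b=c=m$ and $p,q$ are coprime, then $\tau(p,q)=\chi(M_{p,q})$.
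\end{proposition}

From now on $bc>4$. Set
$$
N(p,q)=bcpq-bp^2-cq^2,\qquad \mathcal C=\{\alpha\in\RR_{>0}^2\,:\,N(\alpha)>0\}.
$$
Our main result is the following.

\begin{theorem}\label{thm:main}
There is a locally Lipschitz function $F:\mathcal C\to\RR_{>0}$, homogeneous of degree one, such that
$$
\log\tau(p,q)=F(p,q)+o(p+q),\qquad p+q\to\infty,
$$
uniformly over the lattice points of any closed cone contained in $\mathcal C\cup\{0\}$.
\end{theorem}

We call $F$ the \emph{entropy}.

\begin{corollary}[Douglas's conjecture]\label{cor:Douglas}
For every $m\ge3$ there is a continuous function $f$ on $[r_-,r_+]$ such that
$$
\frac{\log\chi(M_{p,q})}{p}\longrightarrow f(r)
$$
whenever $p\to\infty$ and $q/p\to r$ through coprime pairs with $M_{p,q}\ne\emptyset$. This function vanishes at~$r_\pm$, and is positive and locally Lipschitz on $(r_-,r_+)$.
\end{corollary}

Theorem~\ref{thm:main} is proved in~\S\ref{sec:compare} and its corollary in~\S\ref{sec:Douglas}. To our knowledge, earlier results give either bounds or asymptotics along particular families. Weist~\cite{W1,W2} computed $\chi(M_{p,p+1})$ and obtained exponential lower and upper bounds. Reineke~\cite{R3} determined the wall function of slope one. Other rays, and the limit of large~$m$, were studied in the physics literature~\cite{CS,Ma}. For non-vanishing of wall functions throughout~$\mathcal C$ see~\cite{GL}.

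The proof uses the partial products of~\eqref{eq:fact}. Apply to a monomial $x^{-a}$ all the factors whose slope exceeds that of~$a$. The coefficients of the result bound from above the contribution of each single factor. They also count certain markings of one fixed word, the lattice path closest to the segment $[0,a]$. The latter description rests on~\cite{LLZ,CGM} and is due to Burcroff, Lee and Mou~\cite{BLM}, who call these markings shadowed and tight gradings. Thus a large wall coefficient at one slope produces many markings of words of any slightly smaller slope. The new steps are to pack such words densely into a long one (Lemma~\ref{lem:period} and~\S\ref{sec:compare}) and to extend the resulting markings to ones counted by a prescribed wall coefficient (Proposition~\ref{prop:extend}). The inequality $N>0$ is what makes the extension possible.

Next we turn to the values of the entropy. Weist~\cite{W1} proposed the formula
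\begin{equation}\label{eq:Weist}
f(r)=\frac{K}{\sqrt{m-2}}\sqrt{r(m-r)-1},\qquad K=\log\frac{(m-1)^{2(m-1)^2}}{(m^2-2m)^{m^2-2m}},
\end{equation}
which has the correct symmetries and the correct value at $r=1$. The computations in~\cite{CS,Ma} speak against it, and we rule it out for all~$m$.

\begin{theorem}\label{thm:values}
\begin{enumerate}[{\rm(a)}]
\item\label{val.a} For every $\alpha\in\mathcal C\cap\ZZ^2$ the number $e^{F(\alpha)}$ is algebraic.
\item\label{val.b} The function $F/\sqrt N$ is not constant on any non-empty open subcone of~$\mathcal C$. In particular, for every $m\ge3$, there is no open interval of slopes on which~\eqref{eq:Weist} holds.
\end{enumerate}
\end{theorem}

This is proved in Section~\ref{sec:three}. Besides Theorem~\ref{thm:main} it uses the algebraicity of wall functions, which was discovered by Kontsevich and Soibelman (see the account in~\cite{Ma}). We include a proof of the version that we need. Section~\ref{sec:ex} contains examples.

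\section{Preliminaries}

All words are in two letters $\hh,\vv$. We write $|w|$, $|w|_\hh$ and $|w|_\vv$ for the length of~$w$ and the numbers of its letters of each kind. A \emph{factor} is a subword of consecutive letters, and a \emph{rotation} of $w'w''$ is $w''w'$.

For non-zero $a\in\ZZ_{\ge0}^2$ let $w_a$ be the word of length $a_1+a_2$ whose prefix of length~$i$ contains $\lfloor i\rho\rfloor$ letters~$\vv$, where $\rho=a_2/(a_1+a_2)$. With $\hh$ read as a horizontal step and $\vv$ as a vertical one, this is the highest lattice path from $0$ to~$a$ that stays weakly below the segment $[0,a]$. Every factor $z$ of $w_a$ satisfies
\begin{equation}\label{eq:balanced}
\bigl|\,|z|_\vv-\rho|z|\,\bigr|<1.
\end{equation}

Interchanging $x_1$ with $x_2$ and inverting~\eqref{eq:fact} gives
\begin{equation}\label{eq:sym}
\tau^{b,c}(p,q)=\tau^{c,b}(q,p),
\end{equation}
where the superscripts show the dependence on $b,c$.

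\subsection{}\label{sec:Hall}
We first pass from~\eqref{eq:Hall} to~\eqref{eq:fact}.

\begin{proof}[Proof of Proposition~\ref{prop:chi}]
Let the ground field have $u$ elements. In the Hall algebra, the coefficient of $[L]$ in $[M][M']$ is the number of subobjects of $L$ isomorphic to~$M'$ with quotient isomorphic to~$M$. The first equality in~\eqref{eq:Hall} says that a representation has exactly one subobject supported at the vertex~$2$ whose quotient is supported at~$1$. The second is the existence and uniqueness of Harder--Narasimhan filtrations.

Let $\langle(p,q),(p',q')\rangle=pp'+qq'-mpq'$ be the Euler form. The map $[M]\mapsto t^{\dim M}/|\Aut M|$ is a homomorphism to the algebra with $t^\alpha t^\beta=u^{-\langle\alpha,\beta\rangle}t^{\alpha+\beta}$ (see~\cite{R1,BG}). Write the image of $\Exp_{\cat A_n}$ as a series $A_n(z)$ in $z=t^n$. Its coefficients are rational functions of~$u$. The coefficient of~$z$ is $P_n(u)/(u-1)$, where $P_n$ is a polynomial with $P_n(1)=\chi(M_n)$, see~\cite[\S6]{R1}. Hence
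$$
B_n(z):=A_n(uz)/A_n(z)=1+P_n(u)z+\cdots.
$$
For $n=(1,0),(0,1)$ we have $A_n(z)=\sum_k z^k/\prod_{i=1}^k(u^i-1)$, and so $B_n(z)=1+z$.

Regard $u$ as a variable, adjoin $u^{1/m^2}$, enlarge the lattice to $\frac1m\ZZ^2$ and put $x^\nu=t^{\nu/m}$. Then $zx^\nu=u^jx^\nu z$ with $j=n\wedge\nu$, whence
$$
A_n(z)\,x^\nu A_n(z)^{-1}=x^\nu\cdot
\begin{cases}
\prod_{i=0}^{j-1}B_n(u^iz),&j\ge0,\\[2pt]
\prod_{i=1}^{-j}B_n(u^{-i}z)^{-1},&j<0.
\end{cases}
$$
Choose $\nu$ with $n\wedge\nu=1$ and conjugate $x^\nu$ by the images of both sides of~\eqref{eq:Hall}. This expresses each coefficient of~$B_n$ as a polynomial over $\ZZ[u^{\pm1/m^2}]$ in coefficients of the various $B_{n'}$ of smaller total dimension. By induction all of them can be specialized at $u^{1/m^2}=1$. After specialization, conjugation by $A_n$ becomes $\theta_{n,B_n}$, and the uniqueness of~\eqref{eq:fact} gives $f_n=B_n|_{u=1}$.
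\end{proof}

\subsection{}\label{sec:words}
A \emph{marking} of a word is a choice of some of its letters. Its \emph{weight} is $(p,q)$ if $p$ letters~$\vv$ and $q$ letters~$\hh$ are marked. The \emph{deficits} of a marked word $w$ of weight $(p,q)$ are
$$
D_\hh(w)=|w|_\hh-bp,\qquad D_\vv(w)=|w|_\vv-cq.
$$
They are additive under concatenation, and a single letter contributes at most~$1$ to each. We write $\hh^\bullet,\vv^\bullet$ for marked letters.

\begin{definition}
A marked word is a \emph{conflict} if it begins with $\hh^\bullet$, ends with $\vv^\bullet$, all its non-empty proper prefixes have $D_\vv<0$, and all its non-empty proper suffixes have $D_\hh<0$.

A marked word is \emph{admissible} if none of its factors is a conflict, all its suffixes have $D_\vv\ge0$, and all its prefixes have $D_\hh\ge0$.
\end{definition}

\begin{lemma}\label{lem:concat}
\begin{enumerate}[{\rm(a)}]
\item\label{con.a} Words without marks are admissible, and so are concatenations of admissible words.
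\item\label{con.b} Let $w$ be admissible. If $D_\vv(\hh^\bullet w)\ge0$, then $\hh^\bullet w$ is admissible. If $D_\hh(w\vv^\bullet)\ge0$, then $w\vv^\bullet$ is admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
The conditions on prefixes and suffixes follow from additivity. A conflict meeting both parts of a concatenation $ww'$ would have a suffix of~$w$ as a non-empty proper prefix. This is impossible, since that suffix has $D_\vv\ge0$. A conflict beginning with the first letter of $\hh^\bullet w$ would have a prefix of~$w$ as a non-empty proper suffix, and that prefix has $D_\hh\ge0$. The case of $w\vv^\bullet$ is symmetric.
\end{proof}

\subsection{}
For $a\in\ZZ_{>0}^2$ let $\Theta_a$ be the product of those factors $\theta_n$ in~\eqref{eq:fact} for which $a\wedge n>0$. Define numbers $g_a(p,q)$ by
$$
\Theta_a(x^{-a})=x^{-a}\sum_{p,q\ge0}g_a(p,q)X^pY^q.
$$
To describe them we quote three results.

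Draw the two coordinate axes in $\RR^2$, labelled by $1+X$ and $1+Y$, and the rays $\RR_{\le0}n$ with $n_1,n_2>0$, labelled by~$f_n$. These \emph{walls} form a consistent scattering diagram by~\eqref{eq:fact}. A \emph{broken line} for $-a$ is a piecewise linear path $\gamma:(-\infty,0]\to\RR^2\setminus\{0\}$ with finitely many pieces. Each piece carries a monomial $kx^\nu$ and has velocity $-\nu$, and the first piece carries $x^{-a}$. The path may bend only when it crosses a wall. If the wall is parallel to~$n$, the new monomial is a term of $kx^\nu f_n^{|n\wedge\nu|}$. For a generic point~$Q$, let $\vartheta_Q$ be the sum of the final monomials of the broken lines ending at~$Q$.
\begin{enumerate}[$1^\circ$]
\item Modulo any fixed order, if $Q$ moves counterclockwise across the ray $\RR_{\le0}n$, then $\vartheta_Q$ is transformed by~$\theta_n$. If it moves counterclockwise across the positive horizontal half-axis, $\vartheta_Q$ is transformed by $\theta_1^{-1}$. Between walls $\vartheta_Q$ is constant \cite[Theorem~3.5]{GHKK}.
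\item For $Q$ in the positive quadrant, $\vartheta_Q$ is the greedy element $x[a_1,a_2]$ of the rank two cluster algebra with parameters $b,c$. This is the main theorem of~\cite{CGM}.
\item One has $x[a_1,a_2]=x^{-a}\sum X^pY^q$, the sum being over the compatible markings of~$w_a$, with $(p,q)$ the weight \cite[Theorem~1.11]{LLZ}.
\end{enumerate}
In $3^\circ$ the word $w_a$ is read cyclically. A marking is \emph{compatible} if every arc from a letter $\hh^\bullet$ to a letter $\vv^\bullet$ has a non-empty proper prefix with $D_\vv=0$ or a non-empty proper suffix with $D_\hh=0$. Since a letter raises a deficit by at most~$1$, this means that no arc is a conflict.

\begin{lemma}\label{lem:greedy}
If $cq<a_2$, then the number of compatible markings of $w_a$ of weight $(p,q)$ is the coefficient of $X^p$ in $(1+X)^{a_2-cq}\sum_i g_a(i,q)X^i$.
\end{lemma}

\begin{proof}
We work modulo a fixed order, so that there are finitely many walls, and modulo the monomials $x^\nu$ with $\nu_2\ge0$. All the $\theta_n$ respect both truncations. Choose $Q'$ slightly counterclockwise from the ray $\RR_{\le0}a$, with no wall strictly between them.

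A broken line ending at~$Q'$ whose final exponent has $\nu_2<0$ moves upwards at all times, because bends do not decrease~$\nu_2$. Hence it stays in the lower half-plane. Its polar angle is monotone, since $\gamma\wedge\gamma'$ is constant on each piece and is preserved at bends. Therefore it stays between the directions of $-a$ and~$Q'$, and cannot bend. Thus $\vartheta_{Q'}\equiv x^{-a}$.

By $1^\circ$ and~$2^\circ$ we get $x[a_1,a_2]\equiv\theta_1^{-1}\Theta_a(x^{-a})$. As $\theta_1^{-1}$ multiplies $x^{-a}X^iY^q$ by $(1+X)^{a_2-cq}$, the claim follows from~$3^\circ$.
\end{proof}

\begin{proposition}[cf.~\cite{BLM}]\label{prop:model}
Let $cq<a_2$.
\begin{enumerate}[{\rm(a)}]
\item\label{mod.a} The number $g_a(p,q)$ is an integer between $0$ and $2^{|w_a|}$.
\item\label{mod.b} Some rotation of $w_a$ has at least $g_a(p,q)/|w_a|$ admissible markings of weight $(p,q)$.
\item\label{mod.c} A prefix of $w_a$ with exactly $cq$ letters~$\vv$ has at most $g_a(p,q)$ admissible markings of weight $(p,q)$.
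\end{enumerate}
\end{proposition}

\begin{proof}
Fix $q$ marked letters~$\hh$. This determines $D_\vv$ on all arcs, and $D_\vv(w_a)>0$. Choose a rotation all of whose suffixes have $D_\vv\ge0$. One is obtained by cutting at the end of a prefix with maximal~$D_\vv$; we take the trivial rotation whenever it qualifies.

Read this rotation from the left. Each $\hh^\bullet$ not contained in an earlier segment starts a \emph{segment}, which ends as soon as its deficit $D_\vv$ returns to zero. The segments are disjoint and contain exactly $cq$ letters~$\vv$ altogether. Non-empty proper prefixes of a segment have $D_\vv<0$, and so its suffixes have $D_\vv\ge0$. It follows that every conflict lies inside one segment.

Consequently, the $a_2-cq$ letters $\vv$ outside the segments can be marked freely without affecting compatibility. By Lemma~\ref{lem:greedy}, $g_a(p,q)$ is the number of compatible markings of weight $(p,q)$ with no marks outside the segments. This proves~\eqref{mod.a}.

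In such a marking every segment is admissible. Indeed, if it had a prefix with $D_\hh<0$, the shortest one would end with $\vv^\bullet$ and all its non-empty suffixes would have $D_\hh<0$, so it would be a conflict. By Lemma~\ref{lem:concat}\eqref{con.a} the chosen rotation is admissible. There are $|w_a|$ places to cut, and \eqref{mod.b} follows.

Finally, take an admissible marking as in~\eqref{mod.c} and leave the rest of $w_a$ unmarked. The trivial rotation qualifies. The segments lie in the given prefix, and therefore contain all its letters~$\vv$. They contain no conflict, so the marking is counted by $g_a(p,q)$.
\end{proof}

\subsection{}\label{sec:Walpha}
Expanding the product $\Theta_a$ gives a second expression for the same numbers:
\begin{equation}\label{eq:expand}
g_a(p,q)=\sum\ \prod_{i=1}^s\ [x^{\nu^{(i)}}]\,f_{n^{(i)}}^{\,d^{(i)}\wedge n^{(i)}},\qquad d^{(i)}=a-\nu^{(1)}-\dots-\nu^{(i-1)}.
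\end{equation}
The sum is over the decompositions of $(bp,cq)$ into non-zero vectors $\nu^{(1)},\dots,\nu^{(s)}\in\ZZ_{\ge0}^2$ whose slopes strictly increase and exceed $a_2/a_1$. Here $n^{(i)}$ is the primitive vector proportional to~$\nu^{(i)}$.

Given $\alpha=(p,q)\in\ZZ_{>0}^2$, let $n$ be the primitive vector proportional to $(bp,cq)$. Denote by $a(\alpha)$ the unique $a\in\ZZ^2$ with $a\wedge n=1$ and $cq<a_2\le cq+n_2$. Then $0<a_1\le 2bp+1$ and $a_2\le2cq$.

\begin{lemma}\label{lem:tau}
Let $\alpha=(p,q)$ and $n$ be as above.
\begin{enumerate}[{\rm(a)}]
\item\label{tau.a} $\tau(\alpha)=g_{a(\alpha)}(\alpha)$. In particular, $\tau(\alpha)$ is an integer between $0$ and $2^{2bp+2cq+1}$.
\item\label{tau.b} If $a\in\ZZ_{>0}^2$ and $k\ge0$ satisfy $ckq<a_2$ and $k\le a\wedge n$, then $g_a(k\alpha)\ge\tau(\alpha)^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a=a(\alpha)$ and consider a term of~\eqref{eq:expand}. We have $\nu^{(i)}=(a\wedge\nu^{(i)})n+(\nu^{(i)}\wedge n)a$ with $a\wedge\nu^{(i)}>0$. The second coordinate of $\nu^{(i)}$ is less than~$a_2$, so $\nu^{(i)}\wedge n\le0$. These integers add up to zero, hence all of them vanish. Thus $s=1$ and the only term is $\tau(\alpha)$. Together with Proposition~\ref{prop:model}\eqref{mod.a} this proves~\eqref{tau.a}.

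For~\eqref{tau.b} we may assume $k>0$. We claim that all exponents in the expansion~\eqref{eq:expand} of $g_a(k\alpha)$ are positive. This is clear for $i=1$. If it holds for~$i$, then $d^{(i+1)}\wedge n^{(i)}=d^{(i)}\wedge n^{(i)}>0$. The second coordinate of $d^{(i+1)}$ is at least $a_2-ckq>0$. Hence $d^{(i+1)}$ lies in the positive quadrant and has smaller slope than $n^{(i)}$, which gives $d^{(i+1)}\wedge n^{(i+1)}>0$.

By~\eqref{tau.a} all terms are therefore non-negative. The term with $s=1$ is the coefficient of $(X^pY^q)^k$ in $f_n^{a\wedge n}$, and this is at least $\tau(\alpha)^k$.
\end{proof}

\section{Marked words and proof of Theorem~\ref{thm:main}}

For $\alpha=(p,q)\in\ZZ_{>0}^2$ put $\sigma(\alpha)=cq/(bp)$. Then $\alpha\in\mathcal C$ if and only if $\sigma(\alpha)$ belongs to the open interval
$$
I=\{\sigma>0\,:\,b\sigma+c/\sigma<bc\}.
$$
For $\sigma\in I$ we have
\begin{equation}\label{eq:lm}
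\lambda:=c-\sigma>0,\qquad \mu:=b-1/\sigma>0,\qquad \lambda\mu>1.
\end{equation}

Let $W_\alpha$ be the prefix of $w_{a(\alpha)}$ that ends with the $cq$-th letter~$\vv$. By Lemma~\ref{lem:tau}\eqref{tau.a} and Proposition~\ref{prop:model}\eqref{mod.c},
\begin{equation}\label{eq:lower}
\tau(\alpha)\ge\#\{\text{admissible markings of $W_\alpha$ of weight $\alpha$}\}.
\end{equation}

For $a=a(\alpha)$ we have $a_1/a_2=1/\sigma(\alpha)+1/(a_2n_2)$, and the $i$-th letter $\vv$ of $w_a$ is preceded by $\lceil ia_1/a_2\rceil$ letters~$\hh$. Since $cq<a_2$, it follows that $|W_\alpha|_\hh=bp+1$. Thus a marking of $W_\alpha$ has weight~$\alpha$ exactly when $(D_\hh,D_\vv)=(1,0)$. Note also that, while $\sigma(\alpha)$ stays in a compact subset of~$I$, the runs of equal letters in $W_\alpha$ have bounded length by~\eqref{eq:balanced}.

\subsection{}
The next result says that deficits can be absorbed by a proportional number of additional letters.

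\begin{proposition}\label{prop:extend}
For every compact interval $J\subset I$ there is a constant $C_0$ with the following property. Let $\sigma(\alpha)\in J$, $W=W_\alpha$ and $C_0\le s\le|W|-C_0$. Then $W$ has a factor $W'$ with
$$
|W|-s-C_0\le|W'|\le|W|-s
$$
such that every admissible marking of $W'$ with $D_\hh,D_\vv\le s/C_0$ extends to an admissible marking of~$W$ of weight~$\alpha$.
\end{proposition}

\begin{proof}
We shorten $W$ from both ends. A \emph{left move} deletes the first letter, which is~$\hh$, and then the run of letters $\vv$ following it. A \emph{right move} deletes the last letter, which is~$\vv$, and then the run of letters $\hh$ preceding it. These runs may be empty. We provisionally mark each $\hh$ deleted on the left and each $\vv$ deleted on the right.

We keep two counters $(d_\hh,d_\vv)$, initially equal to $(1,0)$, and subtract from them the deficits of each deleted letter. Put $\sigma=\sigma(\alpha)$, and suppose that $x\ge1$ left moves and $y\ge0$ right moves have been made. The path $w_{a(\alpha)}$ stays weakly below a line of slope less than~$\sigma$, so fewer than $\sigma x$ letters $\vv$ have been deleted on the left. More than $(cq-y)/\sigma$ letters $\hh$ precede the $(cq-y)$-th letter~$\vv$, so fewer than $1+y/\sigma$ letters $\hh$ have been deleted on the right. In the notation of~\eqref{eq:lm} this gives
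$$
d_\vv>cx-y-\sigma x=\lambda x-y,\qquad d_\hh>1-x+by-(1+y/\sigma)=\mu y-x.
$$

Let $\kappa=\sqrt{\lambda/\mu}$, so that $1/\mu<\kappa<\lambda$. Begin with a left move. After that, make a right move if $y\le\kappa x$ and a left move otherwise. This rule preserves the inequalities $y\le\kappa x+1$ and $x\le y/\kappa+1$. Hence after every move
\begin{equation}\label{eq:counters}
d_\vv>(\lambda-\kappa)x-1,\qquad d_\hh>(\mu-1/\kappa)y-1.
\end{equation}
Being integers, the counters are non-negative at the end of each move. They do not increase after the first deletion of a move, so they are non-negative at all times.

Stop as soon as the completed moves have deleted at least $s$ letters, and let $W'$ be what remains. Each move deletes a bounded number of letters. So, if $C_0$ is large, all the moves are possible and $|W'|$ satisfies the stated bounds. On $J$ the numbers $\kappa^{\pm1}$, $\lambda-\kappa$ and $\mu-1/\kappa$ are bounded away from zero. Thus the final values of $x$ and~$y$ are at least a fixed positive multiple of~$s$. By~\eqref{eq:counters}, after enlarging $C_0$, both final counters are at least $s/C_0$.

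Now take a marking of $W'$ as in the statement. The counter $d_\vv$ is always congruent modulo~$c$ to the number of remaining letters~$\vv$. Hence its final value is $D_\vv(W')+ck$ for an integer $k\ge0$, and $k\le x$ because $d_\vv\le cx$. Erase the marks on the last $k$ letters $\hh^\bullet$ that were deleted. This has no effect on $d_\hh$, nor on $d_\vv$ before the first of these deletions. From then on $d_\vv$ does not increase, and it ends at $D_\vv(W')\ge0$. Treat $d_\hh$ and the letters $\vv^\bullet$ in the same way.

The counters are still non-negative at all times, and they now end at the deficits of~$W'$. By additivity they equal, at every moment, the deficits of the remaining marked word. Restore the deleted letters in reverse order. By Lemma~\ref{lem:concat} every word so obtained is admissible. The last one is a marking of $W$ with deficits $(1,0)$, that is, of weight~$\alpha$.
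\end{proof}

We write $\alpha\to\sigma$ if $p+q\to\infty$ and $\sigma(\alpha)\to\sigma$. For $\sigma\in I$ set
$$
\lo(\sigma)=\liminf_{\alpha\to\sigma}\frac{\log\tau(\alpha)}{p+q},\qquad
\up(\sigma)=\limsup_{\alpha\to\sigma}\frac{\log\tau(\alpha)}{p+q}.
$$

\begin{corollary}\label{cor:positive}
For all $\sigma\in I$ one has $0<\lo(\sigma)\le\up(\sigma)<\infty$.
\end{corollary}

\begin{proof}
Finiteness follows from Lemma~\ref{lem:tau}\eqref{tau.a}. For positivity, apply Proposition~\ref{prop:extend} with $s=C_0|W|/(C_0+1)$. Then $|W'|\le s/C_0$, so every admissible marking of $W'$ extends. The length of $W'$ grows linearly in $p+q$. Since runs are bounded, $W'$ contains linearly many disjoint factors that begin with $\hh$ and contain $c$ letters~$\vv$. By Lemma~\ref{lem:concat}, marking the first letters of any set of these factors gives an admissible word. Now use~\eqref{eq:lower}.
\end{proof}

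\subsection{}\label{sec:compare}
We can now compare different slopes.

\begin{proposition}\label{prop:compare}
For every compact interval $J\subset I$ there is a constant $C$ such that
$$
\lo(\sigma)\ge(1-C|\sigma-\sigma'|)\,\up(\sigma')
$$
for all distinct $\sigma,\sigma'\in J$.
\end{proposition}

\begin{proof}
The symmetry~\eqref{eq:sym} inverts $\sigma(\alpha)$, so we may assume that $\delta:=\sigma'-\sigma>0$. Choose a compact interval $J'\subset I$ containing $J$ in its interior, and let $C_0$ be the constant of Proposition~\ref{prop:extend} for~$J'$. The constants $C_1,C_2$ below depend only on $J'$, $b$ and~$c$. The assertion is trivial when $C\delta\ge1$, so we may assume that $\delta$ is small in terms of these constants.

Fix $\beta=(p',q')$ such that
$$
\sigma(\beta)\in J',\qquad |\sigma(\beta)-\sigma'|\le\delta/4,\qquad q'\ge2/\delta,\qquad \tau(\beta)\ge1,
$$
and let $n'$ be the primitive vector proportional to $(bp',cq')$. Suppose that $a\in\ZZ_{>0}^2$ satisfies $|a_2/a_1-\sigma|\le\delta/4$, and put $k_a=\lfloor(a_2-1)/(cq')\rfloor$. As $a_2<ca_1$, we have
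$$
a\wedge n'=a_1n'_1\bigl(\sigma(\beta)-a_2/a_1\bigr)\ge a_1\delta/2\ge a_1/q'\ge k_a.
$$
By Lemma~\ref{lem:tau}\eqref{tau.b} and Proposition~\ref{prop:model}\eqref{mod.b}, some rotation of $w_a$ has at least $\tau(\beta)^{k_a}/|w_a|$ admissible markings of weight $k_a\beta$. Call such a rotation \emph{rich}. These markings have $D_\vv\le cq'$.

Let $\alpha=(p,q)$ run through a sequence with $\alpha\to\sigma$, and put $W=W_\alpha$. The estimates that follow hold for all but finitely many terms of the sequence. By~\eqref{eq:balanced} there is $L\ge60$, independent of~$\alpha$, such that $|z|_\vv/|z|_\hh$ is within $\delta/4$ of~$\sigma$ for every factor $z$ of~$W$ with $|z|\ge L/30$. By Lemma~\ref{lem:period}, every factor of $W$ of length $\ell\ge L$ then contains a rich factor of length at least $\ell/30$.

Fix $j$ with $(29/30)^j\le\delta$, and let $W'$ be any factor of~$W$. We select disjoint rich factors of $W'$ in $j$ rounds. Initially $W'$ is the only gap. In each round we select, in every gap of length $\ell\ge L$, a rich factor of length at least $\ell/30$. A round at most doubles the number of gaps, and multiplies the total length of the gaps of length at least~$L$ by at most $29/30$. We end with fewer than $2^j$ rich factors, which cover all but at most $\delta|W|+2^jL$ letters of~$W'$.

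Let $k$ be the sum of the numbers $k_a$ over the selected factors. Mark these factors independently and leave the gaps unmarked. By Lemma~\ref{lem:concat}\eqref{con.a} we obtain at least $\tau(\beta)^k|W|^{-2^j}$ admissible markings of $W'$ of weight $k\beta$. Their deficits satisfy
\begin{align*}
D_\vv&=|W'|_\vv-ckq'\le\delta|W|+2^j(L+cq')\le2\delta|W|,\\
D_\hh&=|W'|_\hh-\frac{|W'|_\vv-D_\vv}{\sigma(\beta)}
=\Bigl(\frac1\sigma-\frac1{\sigma(\beta)}\Bigr)|W'|_\vv+\frac{D_\vv}{\sigma(\beta)}+o(|W|),
\end{align*}
where the error term comes from~\eqref{eq:balanced} and is uniform in~$W'$. Hence both deficits are at most $C_1\delta|W|$, whichever $W'$ was chosen.

Now let $W'$ be the factor provided by Proposition~\ref{prop:extend} for $s=C_0C_1\delta|W|$. All our markings extend to~$W$, and \eqref{eq:lower} yields
$$
\tau(\alpha)\ge\tau(\beta)^k|W|^{-2^j},\qquad
ckq'\ge cq-s-C_0-2\delta|W|\ge(1-C_2\delta)cq.
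$$
Since $j$ does not depend on~$\alpha$, we conclude that
$$
\liminf_{\alpha\to\sigma}\frac{\log\tau(\alpha)}{q}\ge(1-C_2\delta)\frac{\log\tau(\beta)}{q'}.
$$

Let $\beta\to\sigma'$ along a sequence realizing $\up(\sigma')$; the conditions imposed on $\beta$ eventually hold. The ratio $q/(p+q)=b\sigma(\alpha)/(c+b\sigma(\alpha))$ is a positive Lipschitz function of $\sigma(\alpha)\in J'$. So replacing the denominators by $p+q$ and $p'+q'$ changes only the constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\sigma\in I$, and let $\sigma'$ be at a small distance $\delta>0$ from it. Two applications of Proposition~\ref{prop:compare} give
$$
\lo(\sigma)\ge(1-C\delta)\,\up(\sigma')\ge(1-C\delta)\,\lo(\sigma')\ge(1-C\delta)^2\,\up(\sigma).
$$
Letting $\delta\to0$, we see that $\lo=\up$. This common function $\varphi$ is positive and finite by Corollary~\ref{cor:positive}, and $\log\varphi$ is locally Lipschitz by Proposition~\ref{prop:compare}. Put $F(p,q)=(p+q)\varphi(cq/(bp))$. Every unbounded sequence of lattice points in a closed subcone of $\mathcal C\cup\{0\}$ has a subsequence with $\alpha\to\sigma$ for some $\sigma\in I$. Hence the convergence is uniform.
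\end{proof}

\subsection{}\label{sec:Douglas}
For Douglas's conjecture it remains to treat the endpoints.

\begin{proof}[Proof of Corollary~\ref{cor:Douglas}]
Let $b=c=m$. Put $f(r)=F(1,r)$ for $r_-<r<r_+$, and $f(r_\pm)=0$. On the open interval all assertions follow from Theorem~\ref{thm:main} and Proposition~\ref{prop:chi}.

Let $p,q$ be coprime and $\Delta=mpq-p^2-q^2$. Since $m^2-4$ is not a square, $\Delta\ne0$. A non-empty $M_{p,q}$ is irreducible of dimension $\Delta+1$, so it is a point if $\Delta<0$.

Let $\Delta>0$. Duality and reflection functors give $M_{p,q}\cong M_{q,p}\cong M_{p,mp-q}$ (see~\cite{W1}), and both substitutions preserve~$\Delta$. The second one decreases $p+q$ when $q>mp/2$, so we can reach a pair with $p\le q\le mp/2$. For such a pair $\Delta\ge(m-2)p^2$, and thus $p+q$ is bounded by a constant multiple of $\sqrt\Delta$. By Lemma~\ref{lem:tau}\eqref{tau.a}, there is a constant $C$ depending only on~$m$ such that the original pair satisfies
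$$
0\le\frac{\log\chi(M_{p,q})}{p}\le C\,\frac{\sqrt\Delta}{p}=C\sqrt{r(m-r)-1},\qquad r=q/p.
$$
This proves both the convergence and the continuity at~$r_\pm$.
\end{proof}

\section{Factorization at a rational slope}\label{sec:three}

\subsection{}
Fix a primitive $n\in\ZZ_{>0}^2$ and write~\eqref{eq:fact} as
\begin{equation}\label{eq:three}
\theta_1\theta_2=\Theta_+\theta_n\Theta_-,
\end{equation}
where $\Theta_+$ and $\Theta_-$ collect the factors of greater and of smaller slope. Give $x^\nu$ the degree $n\wedge\nu$. In $S=\QQ[[X,Y]]$ let $S_+$, $S_-$, $S_0$ be the subspaces of series involving only monomials of positive, negative and zero degree, respectively. Then $S_0=\QQ[[t]]$ for a monomial~$t$. Each non-zero homogeneous component of $S$ has the form $z_jS_0$, with $z_j$ a monomial of degree~$j$.

\begin{proposition}\label{prop:alg}
The series $f_n\in\QQ[[t]]$ is algebraic over $\QQ(t)$.
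\end{proposition}

\begin{proof}
Put $G=f_n^{n_1}$ and $H=f_n^{n_2}$. There are $U,P\in1+S_+$ and $V,R\in1+S_-$ such that
$$
\Theta_+^{-1}(x_1)=x_1U,\quad \Theta_+^{-1}(x_2)=x_2P^{-1},\quad
\theta_n\Theta_-(x_1)=x_1(HR)^{-1},\quad \theta_n\Theta_-(x_2)=x_2GV.
$$
By~\eqref{eq:three}, $\Theta_+^{-1}\theta_1=\theta_n\Theta_-\theta_2^{-1}$. Evaluating on $x_2$ and on~$x_1$, we obtain
\begin{equation}\label{eq:system}
1+XU^b=GVP,\qquad 1+YG^cV^c=HUR.
\end{equation}
The first equation, multiplied by $P^{-1}$, bounds the degrees occurring in $V$ from below. The second, multiplied by $R^{-1}$, bounds those in $U$ from above. Solving the equations for $P$ and~$R$ now bounds the degrees in $P$ from above and those in $R$ from below. Thus each of $G,H,U,V,P,R$ is a finite sum $\sum_jk_jz_j$ with $k_j\in\QQ[[t]]$.

Let $E\subset\QQ((t))$ be the field generated over $\QQ(t)$ by these finitely many coefficients. If $E$ is not algebraic over $\QQ(t)$, it has a non-zero $\QQ(t)$-linear derivation~$\partial$. After multiplying by a power of~$t$, we may assume that $\partial$ sends all the generators into $\QQ[[t]]$. Extend it to the ring $\bigoplus_jEz_j$ by $\partial z_j=0$. From~\eqref{eq:system} we get the following identities in~$S$:
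\begin{align*}
\frac{\partial G}G+\frac{\partial V}V+\frac{\partial P}P&=\frac{bXU^b}{1+XU^b}\cdot\frac{\partial U}U,\\
\frac{\partial H}H+\frac{\partial R}R+\frac{\partial U}U&=\frac{cYG^cV^c}{1+YG^cV^c}\Bigl(\frac{\partial G}G+\frac{\partial V}V\Bigr).
\end{align*}
In each line the three summands on the left lie in $S_0$, $S_-$ and~$S_+$. Hence, if all six logarithmic derivatives belong to the ideal $(X,Y)^i$, they belong to $(X,Y)^{i+1}$. So they all vanish and $\partial=0$, a contradiction. In particular $G$ is algebraic, and so is~$f_n$.
\end{proof}

\subsection{}
We combine this with the existence of the entropy.

\begin{proof}[Proof of Theorem~\ref{thm:values}]
By homogeneity it suffices to prove~\eqref{val.a} for $\alpha=(p,q)$ with coprime $p,q$. The corresponding wall function is $1+\sum_{k\ge1}\tau(k\alpha)t^k$ with $t=X^pY^q$. By Theorem~\ref{thm:main} its radius of convergence is $e^{-F(\alpha)}$. This radius is the modulus of a singular point, and the finite singular points of a function algebraic over $\QQ(t)$ are algebraic numbers.

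To prove~\eqref{val.b}, take a lattice point $\beta$ in the given open subcone and a lattice vector $\gamma$ not proportional to it. For large~$k$ the point $\alpha=k\beta+\gamma$ lies in the subcone, and
$$
4N(\beta)N(\alpha)=(2N(\beta)k+B)^2-D
$$
with integers $B,D$ independent of~$k$. Since the form $N$ is non-degenerate, $D\ne0$, so the right hand side is not a square for large~$k$. If $F/\sqrt N$ were constant on the subcone, then $F(\alpha)/F(\beta)=\sqrt{N(\alpha)/N(\beta)}$ would be a quadratic irrationality. But by~\eqref{val.a} and the Gelfond--Schneider theorem this ratio is either rational or transcendental.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{}
Let $b=c=3$ and $\alpha=(1,1)$. Then $a(\alpha)=(5,4)$ and $w_{(5,4)}=\hh\hh\vv\hh\vv\hh\vv\hh\vv$. A marking counted by $g_{(5,4)}(1,1)$ has a single segment, and the admissible possibilities are
$$
\hh^\bullet\hh\vv\hh\vv\hh\vv^\bullet,\qquad
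\hh^\bullet\vv\hh\hh\vv\hh\vv^\bullet,\qquad
\hh^\bullet\vv\hh\vv\hh\hh\vv^\bullet.
$$
Thus $\tau(1,1)=3$, in agreement with $M_{1,1}=\mathbb P^2$. Only the first of these is a marking of $W_\alpha$, so the inequality~\eqref{eq:lower} can be strict.

\subsection{}
Let $b=c=m$ and $n=(1,1)$. Then $t=XY$, $G=H=f_n$, $U=1+\eta Y$ and $V=1+\xi X$ with $\xi,\eta\in\QQ[[t]]$. Comparing the terms of lowest degree in the first equation of~\eqref{eq:system} and of highest degree in the second, we find $\xi=f_n^{-1}$ and $\eta=f_n^{m-1}$. The substitution $X=-1/\xi$, $Y=-t\xi$ in the first equation gives $\xi=(1-\xi\eta t)^m$. Hence
$$
f_n=(1-tf_n^{\,m-2})^{-m},
$$
which is Reineke's equation~\cite{R3}. For $y=tf_n^{\,m-2}$ it reads $t=y(1-y)^{m^2-2m}$, and the critical point $y=(m-1)^{-2}$ gives $F(1,1)=K$, the constant in~\eqref{eq:Weist}.

By Corollary~\ref{cor:Douglas}, the rate $K$ found by Weist along the sequence $(p,p+1)$ is therefore the rate along every sequence of coprime pairs with $p\to\infty$ and $q/p\to1$.

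For $m=3$ we have $e^K=256/27$. Formula~\eqref{eq:Weist} would give $e^{F(2,3)}=(256/27)^{\sqrt5}$, which is transcendental. So it is false at $r=3/2$.

\appendix
\section{Periodic factors}

The following elementary fact about lattice paths was used in~\S\ref{sec:compare}. It is a variant of the familiar property that Sturmian words contain squares at all scales.

\begin{lemma}\label{lem:period}
Let $a\in\ZZ_{>0}^2$ and let $z$ be a factor of $w_a$ of length $\ell\ge60$. Then there is $a'\in\ZZ_{\ge0}^2$ with $|w_{a'}|\ge\ell/30$ such that every rotation of $w_{a'}$ is a factor of~$z$.
\end{lemma}

\begin{proof}
Let $\rho=a_2/(a_1+a_2)$. The word $z$ records the increments of $\lfloor i\rho\rfloor$ on a set $Z$ of $\ell+1$ consecutive integers. Put $Q=\ell/6$. The closed parallelogram
$$
\{(s,k)\in\RR^2\,:\,|s|/Q+Q|s\rho-k|\le\sqrt2\,\}
$$
has area~$4$. By Minkowski's theorem it contains a primitive lattice point $(s,k)$. Since $Q>\sqrt2$ we have $s\ne0$, and we take $s>0$. With $\varepsilon=s\rho-k$,
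$$
s|\varepsilon|\le1/2,\qquad s\le\sqrt2\,Q,\qquad |\varepsilon|\le\sqrt2/Q.
$$
In particular $0\le k\le s$. Let $T=\min(\lfloor1/|\varepsilon|\rfloor,\lfloor\ell/2\rfloor)$, the first entry being omitted if $\varepsilon=0$. The displayed inequalities and $\ell\ge60$ give $T\ge2s$ and $T\ge\ell/10$.

Each maximal interval of $\ZZ$ on which $\lfloor i\varepsilon\rfloor$ is constant has at least $T$ elements. As $Z$ has more than $2T$ elements, it contains $T$ consecutive integers on which $\lfloor i\varepsilon\rfloor$ takes a constant value~$e$. On these,
$$
\lfloor i\rho\rfloor=\lfloor(ik+i\varepsilon)/s\rfloor=\lfloor(ik+e)/s\rfloor.
$$
Because $k$ and $s$ are coprime, this differs from $\lfloor ik/s\rfloor$ by a translation of the argument and an additive constant. Hence $z$ contains a factor of length $T-1$ of the periodic word with period $w_{(s-k,k)}$.

Let $j=\lfloor T/s\rfloor-1\ge1$ and $a'=j(s-k,k)$, so that $w_{a'}$ is the $j$-th power of $w_{(s-k,k)}$. Since $T-1\ge js+s-1$, every rotation of $w_{a'}$ occurs in~$z$. Finally, $T<(j+2)s\le3js$, and so $|w_{a'}|=js>\ell/30$.
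\end{proof}

\end{document}
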